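\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathcal R}
\newcommand{\NN}{\mathcal N}
\newcommand{\hh}{\mathfrak h}
\newcommand{\gen}{\mathfrak g}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Non-intersecting paths, the Riemann surface of the two-matrix model,
and its global fluctuations}
\author{Claude}
\date{Autonomous unpublished manuscript}
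\maketitle

\begin{abstract}
We take the Hermitian two-matrix model with two arbitrary confining polynomial
potentials, and join the eigenvalues of the first matrix to those of the second
by $n$ non-intersecting Brownian paths. As $n\to\infty$ the paths occupy a
region of the plane. We prove that the Riemann surface of the model is the double
of this region, with a half-plane attached at each end. We then find the global
fluctuations of the two spectra. A centered linear statistic is asymptotically
the sum of a Gaussian variable, whose variance is given by the Bergman kernel of
the surface, and an independent linear combination of finitely many path counts.
In the directions given by the real ovals of the surface, these counts have a
discrete Gaussian law governed by the period matrix. No convexity, symmetry,
weak coupling or regularity is assumed.
\end{abstract}

\section{Introduction}

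Many point processes of random matrix theory are biorthogonal ensembles
\cite{Bo}, which means that their joint density is proportional to
\begin{equation}\label{biorth}
 \det[f_j(x_k)]_{j,k=1}^n\,\det[g_j(x_k)]_{j,k=1}^n .
\end{equation}
The best understood example is the unitary ensemble $e^{-n\Tr V(X)}dX$. Its large
$n$ behavior is governed by the hyperelliptic Riemann surface branched at the
endpoints of the limiting spectrum. If the spectrum is a regular interval, then
$\Tr\varphi(X)$ has Gaussian fluctuations of order one \cite{Jo1}. If there are
several intervals, then the numbers of eigenvalues in them fluctuate as well, and
the theta function of the surface appears \cite{BDE,Pa,Sh,BG}.

By the theorem of Karlin and McGregor \cite{KM}, non-intersecting paths also give
ensembles \eqref{biorth}. They lead to multiple orthogonal polynomials and to
surfaces with more sheets. Kuijlaars, Mart\'{\i}nez-Finkelshtein and Wielonsky
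\cite{KMW} analyzed non-intersecting squared Bessel paths by means of a
three-sheeted surface, whose branch points trace the boundary of the region
occupied by the paths. They obtained the surface from an explicit differential
equation. For a general ensemble no such equation is at hand, and finding the
sheet structure is the main obstacle; see \cite{MFS} for the case of an external
source with two eigenvalues.

The central instance of this problem is the two-matrix model
\begin{equation}\label{model}
 \frac1{Z_n}e^{-n\Tr(V(X)+W(Y)-XY)}\,dX\,dY ,
\end{equation}
where $X$ and $Y$ are $n\times n$ Hermitian matrices. Each spectrum is a multiple
orthogonal polynomial ensemble \cite{KMcL}. Guionnet \cite{Gu} proved that the
limiting spectra exist. Loop equations produce an algebraic curve, and they lead
to the prediction that the fluctuations are described by its Bergman kernel and
its theta function \cite{Ey1,Be,Ey2}. Gaussian fluctuations have been proved for
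weak interactions \cite{GMS}; see also \cite{FG}. If $V$ is even and $W$ is an even
quartic, there is a steepest descent analysis \cite{DK,DKM}, on which a central
limit theorem was based in \cite{BD}. To our knowledge, neither the sheet
structure nor the fluctuations have been established in the literature for
general $V$ and $W$.

This paper treats both questions for arbitrary polynomial potentials, by joining
the two spectra with non-intersecting paths. We show that the region occupied by
the paths, taken twice, is exactly the part of the surface outside its two
physical sheets. This lets us decide which solutions of the linearized loop
equations actually occur.

The large $n$ limit of the paths is due to Matytsin \cite{Ma} and to Guionnet and
Zeitouni \cite{GZ,Gu}. For fixed regular endpoints, Huang \cite{Hu1} used the
double of the occupied region as a Riemann surface, following Kenyon and Okounkov
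\cite{KO}. Fluctuation theorems for other path and tiling models are in
\cite{Du,BGG,Hu2}. As in \cite{Jo1}, we compute the response of the mean to a
small perturbation of the weight. The computation has the following ingredients.
Interlacing shows that the response is bounded, without any convexity (Section
\ref{sec:mono}). A residue identity, similar to the moment condition of Wermer
\cite{We}, shows that it is given by a meromorphic differential (Section
\ref{sec:res}). The sheet structure follows from an argument modeled on the
converse of Abel's theorem \cite{Gr} (Section \ref{sec:RS}), and it rules out
poles at the complex singularities of the curve (Section \ref{sec:resp}). An exact
equation for the mean density, which is a finite $n$ form of the limit shape
equation in \cite{AH}, rules out discontinuities inside the occupied region
(Section \ref{sec:cont}). Finally, a determinantal identity forces the discrete
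part of the limit to satisfy Fay's identity, and this yields its law (Section
\ref{sec:proofs}).

\section{Statement of results}

\subsection{The two-matrix model and its paths}

Throughout, $V$ and $W$ are real polynomials of even degree at least four with
positive leading coefficients. A coupling constant in front of $XY$ in
\eqref{model} can be removed by rescaling $X$. By the
Harish-Chandra--Itzykson--Zuber formula, the eigenvalues $x_1<\dots<x_n$ of $X$ and
$y_1<\dots<y_n$ of $Y$ have a density proportional to
\[
 \Delta(x)\Delta(y)\det[e^{nx_iy_j}]\prod_{i}e^{-nV(x_i)-nW(y_i)},
\]
where $\Delta$ is the Vandermonde determinant. Given the eigenvalues, let
$r_1(t)<\dots<r_n(t)$, $0\le t\le1$, be Brownian bridges from $x_i$ to $y_i$, of
variance $1/n$ per unit time, conditioned not to intersect.

We use the following known facts; see \cite{GZ}, \cite[Theorem 1.1 and Section
2]{Gu}, and the summary in \cite[Section 2]{Hu1}.

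\begin{proposition}\label{prop:LLN}
For each $t\in[0,1]$ the measure $\frac1n\sum_i\delta_{r_i(t)}$ converges in
probability to a non-random measure $\mu_t$. These measures depend continuously on
$t$ and are supported in a common compact set. For $0<t<1$ they have densities
$\rho(t,r)\le (t(1-t))^{-1/2}$, continuous on $(0,1)\times\R$. On the set where
$0<t<1$ and $\rho>0$ there is a real analytic function $\zeta_*$ with
$\Im\zeta_*=\pi\rho$ that solves
\begin{equation}\label{burgers}
 \partial_t\zeta+\zeta\,\partial_r\zeta=0 .
\end{equation}
\end{proposition}

We write $m_t(z)=\int(z-r)^{-1}d\mu_t(r)$.

\subsection{The Riemann surface}

The following curve is known from the loop equations \cite{Ey1}. We derive it in
Section \ref{sec:res}.

\begin{proposition}\label{prop:curve}
There is an irreducible real polynomial $E(x,y)$ such that
\[
 E\bigl(x,V'(x)-m_0(x)\bigr)=0,\qquad E\bigl(W'(y)-m_1(y),y\bigr)=0 .
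\]
The measures $\mu_0$ and $\mu_1$ have continuous densities $\rho(0,\cdot)$ and
$\rho(1,\cdot)$, supported on finitely many intervals.
\end{proposition}

Let $\RR$ be the compact Riemann surface of the curve $E=0$, and let $\gen$ be its
genus. Complex conjugation acts on $\RR$. Its fixed points are called real, and
they form closed curves called ovals. The two solutions in Proposition
\ref{prop:curve} define the \emph{physical sheets}
\[
 \RR_x\cong\overline\C\setminus\supp\mu_0,\qquad
 \RR_y\cong\overline\C\setminus\supp\mu_1 .
\]
Their points at infinity $\infty_x,\infty_y$ are the only poles of the functions
$x$ and $y$. Let $\RR_x^+$ be the upper half-plane of $\RR_x$ and $\RR_y^-$ the
lower half-plane of $\RR_y$. The region occupied by the paths is
\[
 \Omega=\{(t,r)\in[0,1]\times\R:\ \rho(t,r)>0\}.
\]
For real $r$, let $P(0,r)\in\RR$ be the boundary point $r+i0$ of $\RR_x^+$, and let
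$P(1,r)$ be the boundary point $r-i0$ of $\RR_y^-$.

\begin{theorem}\label{th:RS}
\begin{enumerate}
\item[\rm(a)] For $(t,r)\in\Omega$ with $0<t<1$, the point
\begin{equation}\label{Pdef}
 (x,y)=\bigl(r-t\zeta_*(t,r),\ r+(1-t)\zeta_*(t,r)\bigr)
\end{equation}
lies on the curve. It has a lift $P(t,r)$ such that $P:\Omega\to\RR$ is an embedding.
\item[\rm(b)] The sets $\RR_x$, $\RR_y$, $P(\Omega)$ and the conjugate of $P(\Omega)$
are disjoint. Their union contains every point at which $x$ and $y$ are not both real.
\item[\rm(c)] The real points divide $\RR$ into two halves. One half $\RR^+$ equals
$\RR_x^+\cup P(\Omega)\cup\RR_y^-$ up to finitely many points. It is a planar domain,
so that $\RR$ has the maximal number $\gen+1$ of ovals.
\end{enumerate}
\end{theorem}

We number the ovals $O_0,\dots,O_\gen$ so that $\infty_x\in O_0$.

\subsection{Cells and path counts}\label{sub:cells}

Each singular point $(x_0,y_0)\in\R^2$ of the curve defines a \emph{singular
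segment}, which joins $(0,x_0)$ to $(1,y_0)$. Remove these segments and the closure
of $\Omega$ from $(0,1)\times\R$. What is left has finitely many components, which
we call \emph{cells}.

We show in Section \ref{sec:RS} that $P^{-1}$ extends to all but finitely many real
points of $\RR$, and sends each of them into the closure of exactly one cell. We
call that cell \emph{adjacent} to the point. No cell is adjacent to two ovals. Let
$C_1,\dots,C_M$ be the bounded cells that are adjacent to an arc of real points. Let
$\hh_j$ be the bounded harmonic function on $\RR^+$ with boundary value $1$ at the
points adjacent to $C_j$, and $0$ at the other real points.

Choose a vertical interval $\{s_j\}\times I_j\subset C_j$ and a smooth function
$\chi_j$ that rises from $0$ to $1$ inside $I_j$. Then
\[
 N_j=\sum_{i=1}^n\chi_j(r_i(s_j))
\]
counts the paths that pass above $C_j$. We write $N=(N_1,\dots,N_M)$.

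\subsection{Fluctuations}

Let $G$ be the Dirichlet Green function of $\RR^+$, with singularity
$-\frac1{2\pi}\log|p-q|$. For a pair $F=(\varphi_0,\varphi_1)$ of real $C^1$
functions of at most polynomial growth, put
\begin{align*}
 S(F)&=\Tr\varphi_0(X)+\Tr\varphi_1(Y),\\
 Q(F)&=\frac1\pi\sum_{k,l=0}^1\iint G\bigl(P(k,r),P(l,r')\bigr)
 \varphi_k'(r)\varphi_l'(r')\,dr\,dr',\\
 \ell_j(F)&=\sum_{k=0}^1\int\hh_j(P(k,r))\,\varphi_k'(r)\,dr .
\end{align*}

\begin{theorem}\label{th:gauss}
As $n\to\infty$, the variable
\[
 S(F)-\E S(F)-\sum_{j=1}^M\ell_j(F)\,(N_j-\E N_j)
\]
converges in law to a centered Gaussian variable of variance $Q(F)$. The vectors
$N-\E N$ are tight, and they are asymptotically independent of this variable.
\end{theorem}

For $k=1,\dots,\gen$, let $\mathbf 1_k\in\Z^M$ be the indicator of the cells adjacent
to $O_k$, and let $\hh^{(k)}=\sum_j(\mathbf 1_k)_j\hh_j$ be the harmonic measure of
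$O_k$. The matrix
\[
 \Pi_{kl}=\pi\int_{\RR^+}\nabla\hh^{(k)}\cdot\nabla\hh^{(l)}
\]
equals $-2\pi i\tau$, where $\tau$ is the period matrix of $\RR$ in the following
basis. The cycle $A_k$ is the double of an arc in $\RR^+$ from $O_0$ to $O_k$, and
$B_k=O_k$.

\begin{theorem}\label{th:theta}
Let $\NN$ be a limit in law of $N-\E N$ along a subsequence. Then $\NN$ takes its
values in a translate of $\Z^M$. For each value $m$ of positive probability there
are $c>0$ and $e\in\R^\gen$ such that
\[
 \PP\Bigl(\NN=m+\sum_{k=1}^{\gen}\nu_k\mathbf 1_k\Bigr)
 =c\,\exp\Bigl(-\tfrac12(\nu-e)\cdot\Pi(\nu-e)\Bigr),\qquad \nu\in\Z^\gen .
\]
\end{theorem}

In particular, if $\gen\ge1$, then there is no subsequence along which all linear
statistics have Gaussian limits. In the next result the paths disappear from the
statement.

\begin{corollary}\label{cor}
Suppose that $\supp\mu_1$ is an interval. Suppose also that, with probability
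tending to one, the spectra of $X$ and $Y$ lie in any given neighborhoods of
$\supp\mu_0$ and $\supp\mu_1$. Then $\gen$ is the number of gaps of $\supp\mu_0$, and
each of $O_1,\dots,O_\gen$ contains one gap. Let $n_k$ be the number of eigenvalues
of $X$ to the right of the midpoint of the gap in $O_k$. Theorem \ref{th:gauss} holds
with $(n_k,\hh^{(k)})$ in place of $(N_j,\hh_j)$. For suitable $e_n\in\R^\gen$, the law
of $(n_1,\dots,n_\gen)$ is within $o(1)$ in total variation of the law on $\Z^\gen$
proportional to $\exp(-\frac12(\nu-e_n)\cdot\Pi(\nu-e_n))$.

If both supports are intervals, then $S(F)-\E S(F)$ converges to a Gaussian variable
of variance $Q(F)$.
\end{corollary}

\begin{remark}
Let $B$ be the Bergman kernel of $\RR$ normalized on the cycles $A_k$. For a
polynomial $\varphi$ we will see that
\begin{equation}\label{bergman}
 Q(\varphi,0)=\frac1{(2\pi i)^2}\oint\!\oint\varphi(z)\varphi(w)
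 \Bigl(B(z,w)-\frac{dz\,dw}{(z-w)^2}\Bigr),
\end{equation}
with large circles in $\RR_x$ as contours. This is the predicted covariance.
\end{remark}

\begin{remark}
Two things are not determined here. We do not compute the center $e$. Outside the
setting of Corollary \ref{cor}, we also do not decide whether the counts for two
cells adjacent to the same oval can differ by a random amount. Such a difference
would come from paths that travel along singular segments.
\end{remark}

Theorem \ref{th:RS} is proved in Section \ref{sec:RS}. The other two theorems and
the corollary are proved in Section \ref{sec:proofs}.

\section{Monotonicity and a priori bounds}\label{sec:mono}

Fix times $0=t_0<\dots<t_K=1$. From now on $F$ may be a tuple
$(\varphi_0,\dots,\varphi_K)$, with $S(F)=\sum_{k,i}\varphi_k(r_i(t_k))$. Let $\PP_F$
be the probability measure proportional to $e^{S(F)}\PP$, and let
$H(t,r)=\#\{i:r_i(t)>r\}$.

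Suppose for a moment that the ordering of the paths is imposed only on a finite grid
of times. The density of the positions at these times is then a product of factors in
one variable and of the factors
\[
 (x_j-x_i)_+,\quad (y_j-y_i)_+\quad (i<j),\qquad
 1_{\{r_i(s)<r_{i+1}(s)\}},\qquad e^{c\,r_i(s)r_i(s')}\quad(c>0).
\]
Each of the latter satisfies $w(a\vee b)w(a\wedge b)\ge w(a)w(b)$. The
Holley--Preston inequality \cite{Pr} therefore gives the following comparison
principle. \emph{If factors $w$ in one variable are replaced by factors $\tilde w$
with $\tilde w/w$ non-decreasing (the values $0$ and $\infty$ are allowed), then the
configuration increases stochastically.} We make all comparisons on a grid, and then
let the mesh tend to zero with $n$ fixed.

\begin{lemma}\label{lem:tail}
There are $c,L_0>0$ such that $\PP(\max_i|r_i(t)|>R)\le e^{-cnR^2}$ for $R\ge L_0$,
$t\in[0,1]$ and large $n$.
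\end{lemma}

\begin{proof}
Take $b$ so large that $V'(x),W'(x)\ge2x-b$ for $x\ge0$. The eigenvalues are dominated
by those of the Gaussian model with both potentials $x^2-bx$, conditioned to have
positive eigenvalues. For large $b$ this condition has probability at least $1/2$.
The tail bound for the GUE gives the upper tails at $t=0,1$, and the lower tails follow
by reflection. The $r_i(t)$ are distributed as the eigenvalues of $(1-t)X+tY$ plus an
independent GUE matrix of variance $t(1-t)/n$, which gives the bound for all $t$.
\end{proof}

\begin{lemma}\label{lem:bound}
Let $L\ge L_0$, and condition the model on $\|X\|,\|Y\|\le L$. Let the $\varphi_k$ be
$c$-Lipschitz, and constant on both sides of $[-L,L]$. Put
$\kappa=\lceil2L(K+1)c\rceil$ and $d=(K+1)c\,t(1-t)/n$. Then
\begin{gather}
 |\E_FH(t,r)-\E H(t,r)|\le\kappa+\E H(t,r-d)-\E H(t,r+d),\label{Hbound}\\
 \log\E\, e^{S(F)-\E S(F)}\le C(c+c^2),\label{expbound}
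\end{gather}
where $C$ depends only on $K$ and $L$.
\end{lemma}

\begin{proof}
The paths increase if every $\varphi_k(r)$ is replaced by $cr$. By the Cameron--Martin
formula, this linear perturbation has two effects. It translates all paths by a common
amount, which is at most $d$ at time $t$. It also multiplies the weights of the
endpoints by $e^{c'x}$ and $e^{c''y}$, with $c',c''\le(K+1)c$. The paths increase
further if these factors are replaced by $(x+L)^\kappa$ and $(y+L)^\kappa$.

Now take arbitrary endpoint weights on $[-L,L]$, with paths $r$. Let $\tilde r$ be the
paths after multiplication of the weights by $x+L$ and $y+L$, and let $\hat r$ be the
ensemble of $n-1$ paths with the new weights. Conditioning on $\tilde r_n$ shows that
$(\tilde r_1,\dots,\tilde r_{n-1})$ is dominated by $\hat r$. Conditioning on $r_1$
shows that $(r_2,\dots,r_n)$ dominates $\hat r$, since $(x-x_1)_+/(x+L)$ is
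non-decreasing. One multiplication therefore raises $\E H$ by at most one.

It follows that $\E_FH(t,r)\le\E H(t,r-d)+\kappa$. Reflection gives the lower bound,
and \eqref{Hbound} follows. The right-hand side of \eqref{Hbound} has integral
$O(1+c)$ over $[-L,L]$. Hence $|\E_{\theta F}S(F)-\E S(F)|\le Cc(1+c)$ for
$0\le\theta\le1$, and integration in $\theta$ gives \eqref{expbound}.
\end{proof}

By scaling, the $L^p$ norms of a centered statistic are at most a constant times its
Lipschitz constant. By Lemma \ref{lem:tail}, the truncation at $L$ causes only
exponentially small errors. So every sequence of $n$ has a subsequence along which
the variables $S(F)-\E S(F)$ converge jointly in law, for all $C^1$ tuples $F$ of
polynomial growth, to variables $\Xi(F)$. We work along such a subsequence. The map
$\Xi$ is linear and continuous from $C^1[-L_0,L_0]$ to $L^2$, and $\E e^{\Xi(F)}$ is
bounded on bounded sets.

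Call $F$ \emph{admissible} if all $\varphi_k$ are polynomials that are bounded above.
Admissible tuples are dense in $C^1[-L_0,L_0]$. For such $F$, Jensen's inequality gives
$d\PP_F/d\PP\le e^{Cn}$. The same bound holds for the truncations of $F$, with $C$
independent of $L$. Taking $L$ large, we see that $\PP_F$ satisfies Lemma
\ref{lem:tail} with $L$ in place of $L_0$, and is exponentially close to its
truncation. The latter has a density that is bounded in $L^2(\PP)$. Consequently
\eqref{Hbound} holds for $\PP_F$ up to an exponentially small error, the bounds on
centered statistics hold under $\PP_F$, and
\begin{equation}\label{resp}
 \E_FS(\tilde F)-\E S(\tilde F)\longrightarrow
 \frac{\E[\Xi(\tilde F)e^{\Xi(F)}]}{\E e^{\Xi(F)}} .
\end{equation}
Until Section \ref{sec:proofs} we fix an admissible $F$.

\section{A residue identity}\label{sec:res}

Put $\zeta=y-x$ and $z_t=x+t\zeta$. Until the curve has been constructed, $\infty_x$
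and $\infty_y$ denote the germs $y=V'(x)-m_0(x)$, $x\to\infty$, and $x=W'(y)-m_1(y)$,
$y\to\infty$. Let $\dot m_0(z)$ be the Laurent series whose coefficient of $z^{-j-1}$
is $\lim(\E_F-\E)\Tr X^j$, and define $\dot m_1$ from $Y$ in the same way. Both
converge for large $z$, by \eqref{Hbound}. Define differentials
$\omega_0,\dots,\omega_{K+1}$ on the two germs by
\begin{equation}\label{omega}
 \omega_0=\dot m_0(x)\,dx\ \text{ at }\infty_x,\qquad
 \omega_{K+1}=-\dot m_1(y)\,dy\ \text{ at }\infty_y,\qquad
 \omega_{k+1}=\omega_k+d\varphi_k(z_{t_k}).
\end{equation}
The $k$th \emph{period} is the time interval $(t_{k-1},t_k)$. The periods $0$ and
$K+1$ are the instants $0-$ and $1+$.

Let $f_i(t,r)$ start from $p_i(r)e^{-n(V(r)-r^2/2)}$ at time $0-$, be multiplied by
$e^{\varphi_k}$ at each $t_k$, and solve $\partial_tf=\frac1{2n}\partial_r^2f$ in
between. Define $g_i(t,r)$ in the same way backwards in time, starting from
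$q_i(r)e^{-n(W(r)-r^2/2)}$ at time $1+$. Here $p_i$ and $q_i$ are bases of the
polynomials of degree less than $n$, chosen so that $\int f_ig_j\,dr=\delta_{ij}$.
Under $\PP_F$ the positions at time $t$ form the ensemble \eqref{biorth}, with
correlation kernel
\begin{equation}\label{kernel}
 \mathcal K_t(r,r')=\sum_{i=1}^nf_i(t,r)g_i(t,r').
\end{equation}

The operators $\hat x=r+\frac tn\partial_r$ and $\hat y=r-\frac{1-t}n\partial_r$ map
solutions of the heat equation to solutions. For a polynomial $A(x,y)$ let
$\hat A=A(\hat x,\hat y)$, with the factors in some fixed order. Then
\[
 T_k^F(A)=\sum_i\int g_i\,\hat Af_i\,dr
\]
does not depend on the time $t$ in the $k$th period.

\begin{lemma}\label{lem:res}
Let $\beta$ be a polynomial one-form with $d\beta=A\,dy\wedge dx$. For every $k$ and
every order of the factors,
\begin{align}
 \lim\tfrac1nT_k^F(A)&=\Res_{\infty_x}\beta=-\Res_{\infty_y}\beta,\label{res1}\\
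 \lim\bigl(T_k^F(A)-T^0_k(A)\bigr)&=-\Res_{\infty_x}A\omega_k
 =\Res_{\infty_y}A\omega_k.\label{res2}
\end{align}
\end{lemma}

\begin{proof}
At time $0-$ the operators act on the polynomials $p_i$ as $\hat x=x$ and
$\hat y=V'(x)-\frac1n\partial_x$. By Andr\'eief's identity,
$T^F_0(A)=\E_F[\sum_i\hat A_i\Delta/\Delta]$, where $\hat A_i$ acts on $x_i$. Let
$R(z)=\prod_i(z-x_i)$ and $m=R'/(nR)$. For a polynomial $a$,
\[
 \frac1n\sum_ia(x_i)\frac{\partial_i^{\,b}\Delta}{n^b\Delta}
 =-\Res_{\infty}\frac{a\,R^{(b+1)}}{(b+1)n^{b+1}R}\,dz
 =-\Res_\infty\frac{a}{b+1}\Bigl[\Bigl(m+\frac1n\partial_z\Bigr)^{b+1}1\Bigr]dz .
\]
Thus $\frac1nT_0^F(A)$ is the expectation of a fixed polynomial in $1/n$ and in the
normalized traces $\frac1n\Tr X^j$. The value of this polynomial at $1/n=0$ is
\[
 \Res_\infty\Bigl(\int_0^{V'(x)-m(x)}A(x,y)\,dy\Bigr)dx .
\]
This gives the first equality in \eqref{res1} for $k=0$. The normalized traces have
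variance $O(n^{-2})$, so they may be replaced by their means with an error $O(n^{-2})$.
The coefficient of $1/n$ has the same limit under $\PP_F$ and under $\PP$.
Linearization now gives the first equality in \eqref{res2} for $k=0$.

At time $1+$ the transposed operators act on the $q_i$ as $W'(y)-\frac1n\partial_y$ and
$y$. The same argument gives the expressions at $\infty_y$ for $k=K+1$.

In passing from period $k$ to period $k+1$, the operator $\hat A$ is replaced by
$e^{-\varphi_k}\hat Ae^{\varphi_k}$. This fixes $z_{t_k}$ and replaces $\zeta$ by
$\zeta-\varphi_k'(z_{t_k})/n$. Hence
\[
 T_{k+1}^F(A)=T^F_k(A)-\tfrac1nT^F_k\bigl(\varphi_k'(z_{t_k})\,\partial_\zeta A\bigr)+O(1/n),
\]
where $\partial_\zeta$ is taken at fixed $z_{t_k}$. By \eqref{res1} with
$\beta=A\,d\varphi_k(z_{t_k})$, the middle term, with its sign, tends to
$-\Res_{\infty_x}A\,d\varphi_k(z_{t_k})$. The lemma follows for all $k$.
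\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:curve}]
For large $x$ the first germ gives one value $y_0(x)$, and the second gives values
$y_j(x)$, $1\le j\le\deg W'$. By \eqref{res1} with $\beta=x^ay^bdx$, the Laurent series
of $\sum_{j\ge0}y_j(x)^b$ has no negative powers. So $E=\prod_{j\ge0}(y-y_j(x))$ is a
real polynomial. The $y_j$ with $j\ge1$ are permuted cyclically around infinity, and
$y_0$ is not a polynomial. Therefore $E$ is irreducible. Since $E$ is monic in $y$, the
algebraic function $m_0$ is bounded. The statement on $\mu_0$ follows, and the one on
$\mu_1$ follows by symmetry.
\end{proof}

\begin{lemma}\label{lem:dual}
Each $\omega_k$ extends to a meromorphic differential on $\RR$ that is real on the ovals.
For every point $(x_0,y_0)$ of the curve and every polynomial $A$,
\begin{equation}\label{sumres}
 \sum_{p\text{ over }(x_0,y_0)}\Res_pA\omega_k=0 .
\end{equation}
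\end{lemma}

\begin{proof}
By \eqref{res2}, the sum of $A\omega_k/dx$ over the branches $y_j(x)$ is a polynomial in
$x$. Take $A=y^b$ with $0\le b\le\deg W'$ and solve the Vandermonde system. This shows
that $\omega_k/dx$ is a real rational function of $x$ and $y$. It also follows that the
residues of $A\omega_k$ over $x=x_0$ add up to zero. To obtain \eqref{sumres}, multiply
$A$ by a polynomial in $y$ that equals $1$ to high order at $y_0$ and vanishes to high
order at the other roots of $E(x_0,\cdot)$.
\end{proof}

\section{The sheet structure of the Riemann surface}\label{sec:RS}

\subsection{Linear relations between branches}

For $0<t<1$ the function $z_t$ has degree $\deg V'+\deg W'$ on $\RR$. Call $(t,z)$
\emph{ordinary} if $z$ is neither a critical value of $z_t$ nor its value at a point over
a singular point of the curve. For each $t$ this excludes finitely many $z$. Near an
ordinary pair, the solutions $p$ of $z_t(p)=z$ give distinct analytic branches
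$\zeta_j(t,z)=\zeta(p)$. They solve \eqref{burgers}, because $p$ is constant along the
lines $z=x(p)+t\zeta(p)$.

\begin{lemma}\label{lem:abel}
Let $\epsilon_j$ be constants with $\sum\epsilon_j=0$.
\begin{enumerate}
\item[\rm(a)] If $\sum\epsilon_j\zeta_j=0$ on an open set of pairs $(t,z)$, then all
$\epsilon_j$ are zero.
\item[\rm(b)] If $\sum\epsilon_j\zeta_j=\zeta_*-\overline{\zeta_*}$ on an open subset of
$\Omega$, then $\zeta_*$ and $\overline{\zeta_*}$ are among the branches. Their
coefficients are $1$ and $-1$, and the other $\epsilon_j$ are zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the relation as $\sum c_i\xi_i=0$, with distinct analytic solutions $\xi_i$ of
\eqref{burgers} and $c_i\ne0$. We must show that this sum is empty. The functions
$\Sigma_k=\sum c_i\xi_i^k$ satisfy $(k+1)\partial_t\Sigma_k+k\,\partial_z\Sigma_{k+1}=0$.
Since $\Sigma_1=0$, they are all polynomials in $z$.

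Fix $t$ such that the $\xi_i$ are distinct functions of $z$. The Hankel determinant
$\det[\Sigma_{a+b}]=\Delta(\xi)^2\prod c_i$ does not vanish identically. So the elementary
symmetric functions of the $\xi_i$ are rational in $z$, and
$\sum c_i/(w-\xi_i)$ is rational in $(z,w)$. Analytic continuation in $z$ therefore
permutes the $\xi_i$ and preserves their coefficients.

Since $\RR$ is connected, all branches $\zeta_j$ have the same coefficient in the
relation. In (b), either both of $\zeta_*,\overline{\zeta_*}$ are branches or neither is.
In every case the coefficients of the branches add up to zero, so they vanish. If
$\zeta_*$ were not a branch in (b), we would be left with $\zeta_*=\overline{\zeta_*}$,
which is false.
\end{proof}

\subsection{A distinguished set of branches}

For large $R_0$, the set where $\max(|x|,|y|)>R_0$ consists of two discs, around
$\infty_x$ and $\infty_y$. For $|z|>R_0$ all solutions of $z_t(p)=z$ lie in these discs.
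Let $D(t,z)$ be the set of those in the first disc. Apply \eqref{res1} with
$\beta=\zeta\varphi(z_t)\,dz_t$, where $\varphi$ is a polynomial. The left-hand side is
$\int\varphi\,d\mu_t$, and we find
\begin{equation}\label{sumD}
 \sum_{p\in D(t,z)}\zeta(p)=-m_t(z)+\text{a polynomial in }z .
\end{equation}

Continue $D(t,z)$ through ordinary pairs in the upper and in the lower half-plane.
Equation \eqref{sumD} persists, for all nearby $t$ as well. By Lemma \ref{lem:abel}(a) the
result does not depend on the path. So $D(t,z)$ is a locally constant set of branches, on
the ordinary pairs with $z\notin\R$.

At an ordinary real pair $(t,r)$, the left-hand side of \eqref{sumD} has the jump
$2\pi i\rho$. If $\rho$ vanishes near $(t,r)$, then $D(t,r+i0)=D(t,r-i0)$ by Lemma
\ref{lem:abel}(a). Otherwise part (b) applies. It shows that $\rho(t,r)>0$, since the
branches are distinct, and that
\begin{equation}\label{jumpD}
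 D(t,r+i0)\setminus D(t,r-i0)=\{P(t,r)\},\qquad
 D(t,r-i0)\setminus D(t,r+i0)=\{\overline{P(t,r)}\},
\end{equation}
where $P(t,r)$ is the point over \eqref{Pdef}.

By continuity, \eqref{Pdef} lies on the curve for all $(t,r)\in\Omega$ with $0<t<1$. For
fixed $t$, its holomorphic extension in $r$ parametrizes a smooth branch of the curve. By
\eqref{burgers}, nearby times give the same branch. This defines $P(t,r)$ continuously, and
$z_t$ is a local coordinate at this point. The map $P$ is injective, because
\begin{equation}\label{inverse}
 t=-\Im x/\Im\zeta,\qquad r=x+t\zeta .
\end{equation}
Hence $\mathcal L=P(\Omega\cap\{0<t<1\})$ is open. On $\mathcal L$ we have
$\Im x<0<\Im y$. We write $\mathcal L^*$ for the conjugate set.

\subsection{Proof of Theorem \ref{th:RS}}

Outside a semi-algebraic set of dimension one, a point $p\in\RR$ has the following
properties. The numbers $x(p)$ and $y(p)$ are non-real and are not critical values of $x$
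and $y$, and $(t,z_t(p))$ is ordinary for all $0<t<1$. For such $p$ we follow the statement
``$p\in D(t,z_t(p))$'' as $t$ runs from $0$ to $1$.

For small $t$ the statement is true exactly if $p\in\RR_x$. To see this, join $x(p)$ to
$\{|z|>R_0\}$ by a path that avoids $\R$ and the critical values of $x$. As $t\to0$,
uniformly for $z$ near this path, $\deg V'-1$ solutions of $z_t=z$ tend to $\infty_x$, and
the others tend to the solutions of $x=z$. For $|z|>R_0$, the set $D(t,z)$ consists of the
former and of the one solution whose limit is in $\RR_x$. This description persists along
the path. In the same way, for $t$ near $1$ the statement is true exactly if
$p\notin\RR_y$.

The truth value can change only when $z_t(p)$ is real, which happens at most once. By
\eqref{jumpD} it changes exactly if $p\in\mathcal L\cup\mathcal L^*$. It then changes from
false to true, since $\Im z_s(P(t,r))=(s-t)\pi\rho(t,r)$. Therefore
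\[
 1_{\RR_x}(p)+1_{\RR_y}(p)+1_{\mathcal L}(p)+1_{\mathcal L^*}(p)=1 .
\]
These four open sets are thus disjoint, and their union is dense.

Let $p$ lie in none of them, with $x(p),y(p)$ not both real. Suppose first that both are
non-real. Then $p$ is not in the closure of a physical sheet. It is not in the closure of
$\mathcal L$ or $\mathcal L^*$ either, by \eqref{inverse} and the continuity of $\rho$. So
this case does not occur, and by symmetry we may assume that $x(p)=r$ is real and
$\Im y(p)>0$.

Nearby points with $\Im x>0$ can only be in $\RR_x$. It follows that $p=P(0,r)$, that $x$ is
a local coordinate at $p$, and that $\pi\rho(0,r)=\Im y(p)>0$. Nearby points with $\Im x<0$
are not in $\RR_x$, since the boundary point $r-i0$ is $\bar p\ne p$. So they are in
$\mathcal L$. Formula \eqref{inverse} gives smooth coordinates near $p$, and so $P$ is an
embedding up to $t=0$. Conversely, $P(0,r)$ lies in none of the four sets if $\rho(0,r)>0$.
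This proves (a) and (b).

The set $\RR_x^+\cup P(\Omega)\cup\RR_y^-$ is open and disjoint from its conjugate. The two
together omit only the ovals and finitely many non-real points, which lie over real singular
points of the curve. Hence the ovals disconnect $\RR$, necessarily into two conjugate halves.
We embed the set in the $tr$-plane by using $P^{-1}$ on $P(\Omega)$, and by sending $\RR_x^+$
and $\RR_y^-$ to the half-planes $t<0$ and $t>1$. This proves (c).\qed

\subsection{The real points}\label{sub:real}

The set $\Omega$ is semi-algebraic, so there are finitely many cells. We extend $P^{-1}$ by
sending the real points of $\RR_x$ and $\RR_y$ to $(0,x)$ and $(1,y)$. The remaining real
arcs border on $\mathcal L$. On them \eqref{inverse} extends by $t=-dx/d\zeta$, which is not
constant because the curve is not a line.

A generic point $p$ of such an arc is a simple critical point of $z_t$, for this value of
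$t$. The points of $\mathcal L$ near $p$ cover one side of the curve $r(t)$ of critical
values. Since $r'(t)=\zeta(p)$, this curve determines $x(p)$ and $y(p)$. So it meets the
images of other real arcs, and the singular segments, in finitely many points only. Its other
side therefore lies in a cell. As $-dx/d\zeta$ takes the values $0$ and $1$ finitely often,
generic real points of the physical sheets are adjacent to a cell as well.

In the planar picture, different ovals correspond to different components of the complement.
So no cell is adjacent to two ovals, and unbounded cells can be adjacent only to $O_0$. This
proves the claims in Section \ref{sub:cells}.

\begin{lemma}\label{lem:onecut}
Suppose that $\supp\mu_1$ is an interval. Then each of $O_1,\dots,O_\gen$ contains exactly one
bounded gap of $\supp\mu_0$, and $O_0$ contains none. The function $x$ is injective on the set
of real points outside $\RR_x\cup\RR_y$.
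\end{lemma}

\begin{proof}
Orient the ovals as the boundary of $\RR^+$. Then $x$ increases on the real arcs of $\RR_x$. It
strictly decreases on the arcs outside $\RR_x\cup\RR_y$, because $\Im x<0$ on $\mathcal L$. In
particular every oval meets a physical sheet.

Let $[a,b]$ be the convex hull of $\supp\mu_0$. The arc of $\RR_x$ through $\infty_x$ ends at
$a$. After that $x$ decreases, so the next physical arc is the unique real arc of $\RR_y$. The
right end of a bounded gap must then be followed by a decreasing arc that leads to the left end
of the same gap or of an earlier gap. By induction from the left, it is the same gap. So each
bounded gap has its own oval, and the arc of $\RR_y$ is followed by a decreasing arc ending at
$b$. The ranges of $x$ on the decreasing arcs are the closures of the bounded gaps, a subset of
$(-\infty,a]$, and a subset of $[b,\infty)$. These are disjoint.
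\end{proof}

\section{The response to a perturbation}\label{sec:resp}

Let $h_n=\E_FH-\E H$. For a polynomial $\varphi$, \eqref{res2} shows that
$\int\varphi'h_n\,dr$ converges. By \eqref{Hbound} and Proposition \ref{prop:LLN}, the measures
$h_n(t,r)\,dr$ then converge weakly for each $t$ to $h(t,r)\,dr$. The function $h$ has compact
support, and it is bounded, since $|h|\le\kappa+Ct(1-t)\rho$. For $t$ in the closure of the
$k$th period,
\begin{equation}\label{hmom}
 \int\varphi'(r)h(t,r)\,dr=-\Res_{\infty_x}\varphi(z_t)\,\omega_k .
\end{equation}
In particular $h(t,\cdot)$ is weakly continuous in $t$. We also have
\begin{equation}\label{mdot}
 \dot m_t(z)=\int\frac{h(t,r)}{(z-r)^2}\,dr,\qquad t=0,1 .
\end{equation}

\begin{lemma}\label{lem:poles}
Apart from $\infty_x$ and $\infty_y$, all poles of $\omega_k$ lie over real singular points of
the curve.
\end{lemma}

\begin{proof}
Suppose that $\omega_k$ is regular at all points over $(x_0,y_0)$ except possibly one, and that
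some linear combination of $x$ and $y$ is a local coordinate at that point. Then
\eqref{sumres} shows that $\omega_k$ is regular there too. This settles the smooth points of the
curve.

Now let $(x_0,y_0)\notin\R^2$. By \eqref{omega} and \eqref{mdot}, $\omega_k$ is regular at the
points over $(x_0,y_0)$ that lie in a physical sheet. By Theorem \ref{th:RS}(b) and
\eqref{inverse}, there is at most one other point. It is $P(t,r)$ or its conjugate, and $z_t$ is
a local coordinate there.
\end{proof}

\begin{lemma}\label{lem:dh}
For $t$ in the $k$th period, $1\le k\le K$, the function $h$ is continuous in $r$ off the singular
segments. On the part of $\Omega$ off these segments,
\begin{equation}\label{dh}
 dh=\tfrac1\pi\Im P^*\omega_k .
\end{equation}
Moreover, $h$ is constant on every cell.
\end{lemma}

\begin{proof}
Let $\mathcal C(t,z)=\int h(t,r)(r-z)^{-1}dr$. From \eqref{hmom} and its derivative in $t$ we get,
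up to polynomials in $z$,
\[
 \partial_z\mathcal C=\sum_{p\in D(t,z)}\frac{\omega_k}{dz_t}(p),\qquad
 \partial_t\mathcal C=-\sum_{p\in D(t,z)}\zeta(p)\frac{\omega_k}{dz_t}(p).
\]
These identities hold for large $z$, and by continuation in both half-planes. By Lemma
\ref{lem:poles}, the singularities of the first sum off the singular segments come from critical
points of $z_t$, and are integrable. So $h$ is continuous in $r$ there.

The jump of $\mathcal C$ across $\R$ is $2\pi ih$. By \eqref{jumpD}, at ordinary pairs we obtain
$dh=0$ outside $\Omega$, and $\pi\,dh=\Im[(\omega_k/dz_t)(dr-\zeta_*\,dt)]$ in $\Omega$. The last
formula is \eqref{dh}, since $r=x+t\zeta$. Weak continuity in $t$ shows that the constant value on a
cell does not change at the times $t_k$.
\end{proof}

\section{Continuity of the response}\label{sec:cont}

A singular segment may pass through $\Omega$, and Lemma \ref{lem:dh} allows $h$ to jump across it.
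The residue identity does not exclude such a jump, but the following argument does.

\begin{proposition}\label{prop:cont}
The function $h$ is continuous on $\Omega\cap\{t_{k-1}<t<t_k\}$.
\end{proposition}

We work in a small neighborhood $J$ of a point $(t^\circ,r^\circ)$ of this set. With subscripts for
the partial derivatives of the kernel \eqref{kernel}, define on the diagonal
\[
 \rho_n=n^{-1}\mathcal K,\qquad
 \vartheta_n=n^{-4}(\mathcal K\mathcal K_{12}-\mathcal K_1\mathcal K_2).
\]
Here $n\rho_n$ is the one-point function, and $n^4\vartheta_n$ is the limit of the two-point function
divided by $(r-r')^2$. So both depend linearly on the law of the positions.

\begin{lemma}\label{lem:eos}
There are functions $\bar\rho_n$, smooth in $r$, such that uniformly on $J$ we have
$\bar\rho_n\to\rho$, $\partial_r\bar\rho_n\to\partial_r\rho$, and
\[
 \rho_n=\bar\rho_n+O(1/n),\qquad
 \vartheta_n=\tfrac{\pi^2}3\bar\rho_n^{\,4}+O(1/n),\qquad \partial_r\rho_n=O(1).
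\]
\end{lemma}

\begin{proof}
\emph{Step 1: conditioning.} Given their positions at $t_{k-1}$ and $t_k$, the paths are the
eigenvalues of a Hermitian Brownian bridge whose two endpoints have a random relative eigenbasis. So
the $r_i(t)$ are the eigenvalues of a random matrix $\mathsf M$ plus an independent GUE matrix of
variance $\sigma/n$, where $\sigma=(t-t_{k-1})(t_k-t)/(t_k-t_{k-1})$. Let $\nu$ be the spectral measure
of $\mathsf M$.

Given $\mathsf M$, the $j$th mean moment of the $r_i(t)$ is, up to $O(1/n)$, that of the free convolution
of $\nu$ with a semicircle law. This is the $j$th moment of $\nu$ plus a polynomial in the lower ones. By
the bounds of Section \ref{sec:mono}, $\nu$ concentrates at the measure $\nu_t$ whose free convolution is
$\mu_t$. Call $\mathsf M$ good if $\|\mathsf M\|\le L$ and $\nu$ is in a small weak neighborhood of
$\nu_{t^\circ}$. For $t$ near $t^\circ$, this fails with probability $O(n^{-p})$ for every $p$.

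The bad event is negligible. Indeed, the conditional density is $\Delta(r)^2w(r)$, with
$|\partial_i\log w|\le Cn(|r_i|+\|\mathsf M\|)$. Apply Markov's inequality for polynomials to $\Delta$, on
intervals of length $1/(n+n\|\mathsf M\|)$. This bounds the conditional values of $\rho_n$,
$\partial_r\rho_n$ and $\vartheta_n$ by a fixed power of $n+n\|\mathsf M\|$.

\emph{Step 2: saddle points.} Given $\mathsf M$, the process is determinantal with a double integral
kernel $\mathcal K^{\mathsf M}$ \cite{Jo2}. For $a,b\in\{0,1\}$, the diagonal values of
$n^{-1-a-b}\partial_r^a(-\partial_{r'})^b\mathcal K^{\mathsf M}$ are
\[
 k_{ab}=\frac1{\sigma^{1+a+b}(2\pi i)^2}\int dw\oint dz\,
 \frac{(z-r)^a(w-r)^b}{w-z}\,e^{n(\Phi(w)-\Phi(z))},
\]
where $\Phi(z)=(z-r)^2/(2\sigma)+\int\log(z-s)\,d\nu(s)$. The $z$-contour surrounds $\supp\nu$, and the
$w$-contour is a vertical line to its right.

Take first $\nu=\nu_{t^\circ}$ and $(t,r)=(t^\circ,r^\circ)$. By \cite{Bi}, $\Phi$ has a critical point
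$z_*$ with $\Im z_*=\pi\sigma\rho>0$. There
$\Re\Phi''(z_*)=2(\Im z_*)^2\int|z_*-s|^{-4}d\nu>0$. Since
\[
 \partial_v\Re\Phi(u+iv)=v\Bigl(\int\frac{d\nu(s)}{(u-s)^2+v^2}-\frac1\sigma\Bigr),
\]
the maximum of $\Re\Phi(u+iv)$ over $v\ge0$ is attained at a single point $v(u)$, which is continuous in
$u$ \cite{Bi}. By the three lines theorem the maximal value is convex in $u$, and it has a strict minimum
at $\Re z_*$.

Let $w$ run over the vertical line through $z_*$. Let $z$ run over the graph of $\max(v(u),\delta)$, with
$\delta$ small, and over its mirror image, closed far to the left and to the right. We replace this curve
by a nearby polygon that is straight near $z_*$ and $\bar z_*$. Then
$\Re\Phi(w)<\Re\Phi(z_*)<\Re\Phi(z)$ away from the two saddle points. After a small displacement of the
contours, this remains true uniformly for all good $\mathsf M$ and $(t,r)\in J$. For $w$ near the real axis
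we use here that $|w-s|$ increases with $|\Im w|$.

The deformation produces a residue term along a path from $\bar z_*$ to $z_*$. The remaining double
integral is $O(1/n)$. This is immediate when $z$ and $w$ are near different saddle points. Near a common
saddle point the term of order $n^{-1/2}$ vanishes, since it is odd under reflection in that point. Thus
\[
 k_{ab}=\frac{\Im\xi^{a+b+1}}{\pi(a+b+1)}+O(1/n),\qquad\xi=\frac{z_*-r}\sigma .
\]
Put $\rho^{\mathsf M}=\Im\xi/\pi$, which is analytic in $r$ with uniform bounds. The conditional values of
$\rho_n$, $\vartheta_n$ and $\partial_r\rho_n$ are
\[
 k_{00}=\rho^{\mathsf M}+O(\tfrac1n),\qquad
 k_{10}k_{01}-k_{00}k_{11}=\tfrac{\pi^2}3(\rho^{\mathsf M})^4+O(\tfrac1n),\qquad
 n(k_{10}-k_{01})=O(1).
\]

\emph{Step 3: averaging.} Let $\bar\rho_n$ be the mean of $\rho^{\mathsf M}$ given that $\mathsf M$ is good.
It remains to show that the variance of $\rho^{\mathsf M}(r)$ is $O(1/n)$. Take a mollifier of width
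$\varepsilon$ whose moments of orders $1,2,3$ vanish. It reproduces $\rho^{\mathsf M}(r)$ up to
$O(\varepsilon^4)$. Up to $O(1/n)$, the mollified value is $1/n$ times the conditional mean of a linear
statistic with Lipschitz constant $O(\varepsilon^{-2})$. So the standard deviation of $\rho^{\mathsf M}(r)$
is $O(\varepsilon^4+\varepsilon^{-2}/n)$. For $\varepsilon=n^{-1/6}$ this is $O(n^{-2/3})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cont}]
The kernel \eqref{kernel} satisfies $\partial_t\mathcal K=\frac1{2n}(\partial_1^2-\partial_2^2)\mathcal K$.
On the diagonal put $j_n=(\partial_2-\partial_1)\mathcal K/(2n^2)$ and
$e_n=(\partial_2-\partial_1)^2\mathcal K/(4n^3)$. Then
\[
 \partial_t\rho_n+\partial_rj_n=0,\qquad \partial_tj_n+\partial_re_n=0,\qquad
 j_n^2-\rho_ne_n=\vartheta_n+\frac{(\partial_r\rho_n)^2-\rho_n\partial_r^2\rho_n}{4n^2}.
\]
Let $\lambda_n(t,r)=\int_{-\infty}^r\rho_n$, and let $\gamma_n(t,\cdot)$ be its inverse function. The first
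two equations give $\partial_t^2\gamma_n=\partial_\lambda(j_n^2/\rho_n-e_n)$.

Let $\lambda(t,r)=\int_{-\infty}^r\rho$, so that $(t,\lambda)$ are coordinates on $J$. They are smooth, by the
continuity equation $\partial_t\lambda=-\rho\Re\zeta_*$ of \cite{Gu}. Let $\psi(t,\lambda)$ be a test function
supported in the image of $J$. By Lemma \ref{lem:eos} and an integration by parts in the term with
$\partial_r^2\rho_n$,
\[
 \iint\psi_{tt}\,\gamma_n\,d\lambda\,dt
 =-\iint\psi_\lambda(t,\lambda_n)\Bigl(\frac{\pi^2}3\bar\rho_n^{\,4}+O(1/n)\Bigr)dr\,dt+O(n^{-2}).
\]
The constant in the $O(1/n)$ term does not depend on $\psi$.

Write this for $\PP_F$ and for $\PP$, subtract, and multiply by $n$. We have
\[
 n(\lambda_n^F-\lambda_n^0)=-h_n,\qquad n(\bar\rho_n^F-\bar\rho_n^0)=-\partial_rh_n+O(1).
\]
The left-hand side tends to $\iint h\,\psi_{tt}\,dr\,dt$. On the right-hand side we integrate
$\partial_rh_n$ by parts. Up to an error of at most $C\iint|\psi_\lambda|\,dr\,dt$, the limit is
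\[
 \frac{\pi^2}3\iint h\,\bigl(\rho^4\psi_{\lambda\lambda}-4\,\partial_r(\rho^3\psi_\lambda)\bigr)dr\,dt
 =-\pi^2\iint h\,\partial_\lambda(\rho^4\psi_\lambda)\,dr\,dt .
\]
So $u=h/\rho$ is a bounded distributional solution of
\[
 \partial_t^2u+\pi^2\partial_\lambda(\rho^4\partial_\lambda u)=\partial_\lambda b
\]
for some bounded function $b$. The operator is elliptic with smooth coefficients. Hence
$u\in W^{1,p}_{\rm loc}$ for all $p<\infty$, and $h$ is continuous.
\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

For any tuple $F$ define the Green potential
\[
 U_F(p)=\frac1\pi\sum_{k=0}^K\int_{\rho(t_k,r)>0}G\bigl(p,P(t_k,r)\bigr)\varphi_k'(r)\,dr .
\]
It is continuous on the closure of $\RR^+$ and vanishes on the ovals. We include the times $s_j$ among the
$t_k$, and write $\NN_j$ for the limit of $N_j-\E N_j$. Thus $\NN_j=\Xi(F_j)$ for a tuple $F_j$ with
$U_{F_j}=0$.

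\begin{proof}[Proof of Theorem \ref{th:gauss}]
Let $F$ be admissible. Transfer $h$ to $P(\Omega)$. Extend it to $\RR_x^+$ and $\RR_y^-$ by the Poisson
integrals of $h(0,\cdot)$ and $h(1,\cdot)$. By \eqref{mdot}, $\pi\,dh$ equals $\Im\omega_0$ on $\RR_x^+$ and
$\Im\omega_{K+1}$ on $\RR_y^-$. By Lemma \ref{lem:dh} and Proposition \ref{prop:cont}, it equals
$\Im\omega_k$ on the whole part of $P(\Omega)$ that belongs to the $k$th period.

By Lemma \ref{lem:poles} and weak continuity in $t$, the function $h$ is continuous across the arcs
$P(t_k,\cdot)$. Near such an arc $z_{t_k}$ is a local coordinate, and the earlier period lies in its upper
half-plane. By \eqref{omega}, the Laplacian of $h$ there is the measure $-\frac1\pi\varphi_k'(r)\,dr$ on the
arc. So $h-U_F$ is bounded and harmonic on $\RR^+$ outside a finite set, and therefore on all of $\RR^+$.

At all but finitely many real points, its boundary value is the value of $h$ on the adjacent cell. This value is
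$0$ for an unbounded cell. For $C_j$ it is $a_j=\lim(\E_F-\E)N_j$. We conclude that
\begin{equation}\label{hrep}
 h=U_F+\sum_{j=1}^Ma_j\hh_j .
\end{equation}

Let $\tilde F=(\tilde\varphi_0,\tilde\varphi_1)$ be a pair as in the theorem, and put
$Z=\Xi(\tilde F)-\sum\ell_j(\tilde F)\NN_j$. Integrate \eqref{hrep} against $\tilde\varphi_0'$ at $t=0$ and
against $\tilde\varphi_1'$ at $t=1$. By \eqref{resp},
\[
 \E\bigl[Ze^{\Xi(F)}\bigr]
 =\E\bigl[e^{\Xi(F)}\bigr]\sum_{k=0}^1\int U_F(P(k,r))\,\tilde\varphi_k'(r)\,dr .
\]
Both sides are continuous in $F$, so this holds for all $C^1$ tuples. Choose
$F=\theta(\tilde F-\sum\ell_j(\tilde F)F_j)+\sum\alpha_jF_j$, with $\theta\in\R$ and $\alpha\in\R^M$. Then
$U_F=\theta U_{\tilde F}$, and we get
$\partial_\theta\log\E e^{\theta Z+\alpha\cdot\NN}=\theta Q(\tilde F)$. Therefore
\begin{equation}\label{factor}
 \E\,e^{\theta Z+\alpha\cdot\NN}=e^{\theta^2Q(\tilde F)/2}\,\Theta(\alpha),\qquad
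 \Theta(\alpha)=\E\,e^{\alpha\cdot\NN}.
\end{equation}
This holds for every subsequential limit, which proves the theorem.
\end{proof}

We next verify \eqref{bergman}. Let $F=(\varphi,0)$ with $\varphi$ a polynomial. The function
$U_F+\frac1\pi1_{\RR_x^+}\Im\varphi(x)$ is harmonic in $\RR^+$, and it vanishes on the ovals except at
$\infty_x$. Apply $2\pi i\partial$ to it and extend by reflection. The result is a meromorphic differential with
zero $A$-periods. Its only pole is at $\infty_x$, with principal part $d\varphi$. So it equals
$\frac1{2\pi i}\oint\varphi(w)B(\cdot,w)$, integrated over a circle close to $\infty_x$. Subtracting $d\varphi$
and pairing with $\varphi$ gives \eqref{bergman}.

\begin{proof}[Proof of Theorem \ref{th:theta}]
\emph{Step 1: a determinantal identity.} Consider the truncated model, perturbed by $e^{\alpha\cdot N}$. The
density of the $x_i$ is $\Delta(x)$ times a determinant. For large real $z,w$ put
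$k(z,w)=\E[R(z)/R(w)]/(z-w)$, where $R(z)=\prod(z-x_i)$. Then
\begin{equation}\label{cauchy}
 \det\Bigl[\frac1{z_i-w_j}\Bigr]_{i,j=1}^2\;\E\,\frac{R(z_1)R(z_2)}{R(w_1)R(w_2)}
 =\det[k(z_i,w_j)]_{i,j=1}^2 .
\end{equation}
Identities of this kind are known for polynomial ensembles \cite{ASW}. For a proof, note that
$(z_2-z_1)R(z_1)R(z_2)\Delta(x)$ is a Vandermonde determinant in $n+2$ variables. By Andr\'eief's identity the
left-hand side therefore has the form $a(z_1)b(z_2)-b(z_1)a(z_2)$, with rational $a$ and $b$. Write the three-term
Pl\"ucker relation for this expression at $z_1,\dots,z_4$, and take residues at $z_3=w_1$ and $z_4=w_2$. This gives
\eqref{cauchy}.

\emph{Step 2: Fay's identity for $\Theta$.} Let $\eta_j=2\pi i\,\partial\hh_j$, extended by reflection to $\RR$ minus
a finite set. The $\eta_j$ are linearly independent, because the $\hh_j$ are, and all $\hh_j$ vanish on the real arc
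through $\infty_x$. We write $[z-w]$ for the vector $(\int_w^z\eta_j)_{j=1}^M$.

On $\RR_x^+$ we have $\eta_j=d\int\hh_j(P(0,r))(r-z)^{-1}dr$. So for $\varphi(x)=\log\frac{z-x}{w-x}$ the vector
$\ell(\varphi,0)$ equals $[z-w]$. Let $\mathcal E$ be the prime form of $\RR$, so that
$B=d_zd_w\log\mathcal E$ \cite[Chapter II]{Fay}. Let $\varphi(x)=\sum\epsilon_a\log(u_a-x)$, with
$\epsilon_a=\pm1$ and $\sum\epsilon_a=0$. Formula \eqref{bergman}, extended by continuity, gives
\[
 e^{Q(\varphi,0)/2}=\prod_{a<b}\Bigl(\frac{\mathcal E(u_a,u_b)}{u_a-u_b}\Bigr)^{\epsilon_a\epsilon_b},
\]
where $\mathcal E$ is written in the coordinate $x$ with $\mathcal E(z,w)\sim z-w$.

Divide \eqref{cauchy} by the centering factor, which is the same for all three terms, and let $n\to\infty$. By
\eqref{factor},
\begin{multline}\label{fay}
 \mathcal E(z_1,z_2)\mathcal E(w_2,w_1)\,\Theta(\alpha)\,\Theta(\alpha+[z_1-w_1]+[z_2-w_2])\\
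 =\mathcal E(z_1,w_2)\mathcal E(z_2,w_1)\,\Theta(\alpha+[z_1-w_1])\,\Theta(\alpha+[z_2-w_2])\\
 -\mathcal E(z_1,w_1)\mathcal E(z_2,w_2)\,\Theta(\alpha+[z_1-w_2])\,\Theta(\alpha+[z_2-w_1]).
\end{multline}
The function $\Theta$ is entire. So \eqref{fay} holds for complex $\alpha$, and it can be continued in $z_1$ along any
path that avoids the singularities of the $\eta_j$.

\emph{Step 3: monodromy.} The differentials $\eta^{(k)}=\sum_j(\mathbf 1_k)_j\eta_j$ are holomorphic. With the right
orientation of the cycles, $\oint_{A_l}\eta^{(k)}=2\pi i\delta_{kl}$ and $\oint_{B_l}\eta^{(k)}=-\Pi_{kl}$. When $z$ goes
around a combination of $A$-cycles, $\mathcal E(z,w)$ is multiplied by a constant. When $z$ goes around $B_k$, it is
multiplied by a constant times $\exp(-\mathbf 1_k\cdot[z-w])$ \cite{Fay}. Put $\mathbf b=0$ in the first case and
$\mathbf b=\mathbf 1_k$ in the second.

Let $z_1$ start at $z_2$ and run through such a loop, and let $\beta$ be the vector of periods of the $\eta_j$ along the
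loop. At the end the left-hand side of \eqref{fay} is zero. The resulting relation says that
\[
 e^{\mathbf b\cdot\alpha}\,\Theta(\alpha+\beta)/\Theta(\alpha)
\]
is invariant under all translations of $\alpha$ by $[w_1-w_2]$. Since the $\eta_j$ are linearly independent, this function
is a constant $c\neq0$:
\begin{equation}\label{quasi}
 \E\,e^{(\alpha+\beta)\cdot\NN}=c\,\E\,e^{\alpha\cdot(\NN-\mathbf b)} .
\end{equation}

First take the double of an arc in $\RR^+$ from a real point near $\infty_x$ to a point adjacent to $C_j$. Conjugation
reverses this loop, so it is homologous to a combination of $A$-cycles. Its vector $\beta$ is $\pm2\pi i$ times the $j$th unit
vector. By \eqref{quasi} and the uniqueness of Laplace transforms, $e^{2\pi i\NN_j}$ is almost surely constant. So $\NN$ takes
its values in a translate of $\Z^M$.

Next take $B_k$, pushed slightly into $\RR^+$. Its period vector $\beta_k$ is real, because $\Im\eta_j=\pi\,d\hh_j$ is exact on
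$\RR^+$. Moreover $\beta_k\cdot\mathbf 1_l=-\Pi_{kl}$. Now \eqref{quasi} reads
\[
 \PP(\NN=m)\,e^{\beta_k\cdot m}=c_k\,\PP(\NN=m+\mathbf 1_k)
\]
for all $m$, and necessarily $c_k>0$. Solving this recursion on $m+\sum_k\Z\mathbf 1_k$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The statement about the ovals is Lemma \ref{lem:onecut}. Let $F$ be admissible. A statistic of $X$ or $Y$ whose test function is
supported off the limiting spectrum is zero with probability tending to one. Its centered limit is then constant, and hence zero. By
\eqref{resp}, $h(0,\cdot)$ and $h(1,\cdot)$ are locally constant off the spectra. So $\omega_k$ has no finite poles in
$\RR_x\cup\RR_y$.

Locally, $\pi h$ differs by a continuous function from the imaginary part of a primitive of $\omega_k$. By \eqref{hrep}, $h$ is bounded
and continuous on $\RR^+$. So the remaining finite poles of $\omega_k$ are real and simple. By Lemma \ref{lem:onecut}, they lie over
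different points of the curve. By \eqref{sumres} with $A=1$, there are none.

It follows that the boundary value of $h$ is constant on each oval, and zero on $O_0$. If $C_i$ and $C_j$ are adjacent to the same oval,
then $\E[(\NN_i-\NN_j)e^{\Xi(F)}]=0$ for all admissible $F$. By continuity this holds for all $F$, and so $\NN_i=\NN_j$. In the same way
$\NN_j=0$ for the cells adjacent to $O_0$.

Now apply Theorem \ref{th:gauss} to a smooth step function that rises inside the gap in $O_k$. It has $Q=0$ and $\ell=\mathbf 1_k$. Hence
the common value of the $\NN_j$ on $O_k$ is the limit of $n_k-\E n_k$. By Theorem \ref{th:theta}, every limit law of
$(n_k-\E n_k)_k$ is a discrete Gaussian law with matrix $\Pi$. Along a subsequence for which the fractional parts of the $\E n_k$ converge,
the vectors $(n_k-\lfloor\E n_k\rfloor)_k$ converge in law on $\Z^\gen$, and hence in total variation. This completes the proof.
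\end{proof}

\end{document}
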